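\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\St}{{\rm St}}
\newcommand{\Tor}{{\rm Tor}}
\newcommand{\cor}[1]{\langle #1\rangle}

\begin{document}
\title{The dihedral and Galois Lie algebras in depth six}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{An outline}

The Galois group acts on the pro-$l$ fundamental group of
${\mathbb G}_m-\mu_N$. The Lie algebra of the unipotent part of the image,
graded by weight and depth, is the {\it Galois Lie algebra} $C(\mu_N)$.
Goncharov [G2] compared it with the {\it dihedral Lie algebra} $D(\mu_N)$,
which is cut out by the double shuffle and distribution equations and is
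now known to contain it. His main theorems say that in depths $\leq 3$ the
two coincide if $N=1$, and that their diagonal (weight $=$ depth) parts
coincide if $N$ is a prime. They also give formulas for the dimensions.
Conjecture 1.3 of [G2] predicts that for a prime level the diagonal parts
coincide in every depth. Later Goncharov related depth $4$ to the
cohomology of $GL_4$ [G3].

In this paper we go up to depth $6$. Our main conclusion is that

\vskip 2mm
{\it the diagonal conjecture is false for every sufficiently large prime.
Cusp forms on $GL_6$ produce generators of the dihedral Lie algebra which
do not come from the Galois group.}
\vskip 2mm

On the positive side, we find the leading term of the dimension of the
Galois Lie algebra in each depth $\leq 6$, both for a growing prime level
and for $N=1$ and growing weight. In the second case it is the one
predicted by Broadhurst and Kreimer (see [Br]).

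Both results rest on a theorem about modular complexes of rank $\leq6$.
Its natural language is the Koszul duality for Steinberg modules of
Miller, Nagpal, Patzt and Wilson [MNP], [MPW]. Charlton, Radchenko and
Rudenko connected this duality with polylogarithms, and conjectured in all
ranks the generation statement which we need ([CRR], Conjecture 3).

In [G1--3] the modular complex is compared cell by cell with Voronoi's
decomposition by perfect forms. We subdivide the cone of quadratic forms
in a different way, by their minimal vectors in {\it one class modulo $2$}.
This is a coarsening of the $C$-type decomposition of [RB]. In rank
$\leq6$ each piece is spanned by the squares of the lattice vectors in a
slab, and a slab is easy to understand. The intersections of slabs which
matter are cylinders over cubes of dimension $\leq4$, and we treat them by
deletion and contraction.

\section{Formulations of the main results}

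We write $C_{w,m}$ and $D_{w,m}$ for the components of weight $w$ and depth
$m$. In [G2] they are ${\rm Gr}{\cal G}^{(l)}_{-w,-m}(\mu_N)$ and
$\xi_{\mu_N}(D_{-w,-m}(\mu_N))$. Scalars are extended from $\Q$ to $\Q_l$
when necessary. The level $N$ is either $1$ or an odd prime $p$.

\vskip 2mm
{\bf 1. The diagonal Lie algebras}.

\begin{theorem}\label{A}
There is $\kappa>0$ such that for all sufficiently large primes $p$, and
all $l$,
$$
\dim D_{6,6}(\mu_p)-\dim C_{6,6}(\mu_p)\ \geq\ \kappa\, p^3 .
$$
In particular Conjecture 1.3 of {\rm [G2]} fails for all but finitely many
primes.
\end{theorem}

{\bf 2. The dimensions of the Galois Lie algebras}. Define numbers $a_m$ by
$$
\sum_{m\geq1}a_mx^m=-\log\Bigl(1-\frac x2+\frac{x^2}{24}\Bigr)
=\frac x2+\frac{x^2}{12}+\frac{x^3}{48}+\frac{7x^4}{1152}
+\frac{11x^5}{5760}+\frac{13x^6}{20736}+\dots
$$
The next theorem extends the leading terms in Theorems 2.4b), 2.6c) and
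Corollary 2.16 of [G2] from depth $3$ to depth $6$.

\begin{theorem}\label{B} Let $m\leq6$.

a) For fixed $w\geq m$ and $p\to\infty$ one has
$\dim C_{w,m}(\mu_p)\sim a_m\binom{w-1}{m-1}p^m$.

b) For $N=1$ and $w\equiv m \pmod 2$ one has
$$
\dim C_{w,m}=\frac{2a_m}{(m-1)!}\,w^{m-1}+O(w^{m-2}).
$$
\end{theorem}

{\bf 3. The modular complexes}. Let $L$ be a lattice of rank $m$. A
{\it summand} is a saturated sublattice. We use $\Q$-vector spaces graded
by the summands of $L$, with the tensor product
$$
(V\otimes V')(K)=\bigoplus_{K=K_1\oplus K_2}V(K_1)\otimes V'(K_2).
$$
For a primitive vector $v$ take a letter $e_v=e_{-v}$ of degree $\Z v$. In
the cofree Lie coalgebra on these letters let $Q$ be the largest
subcoalgebra whose rank $2$ part is spanned by the {\it triangles}
$$
e_u\wedge e_v+e_v\wedge e_{u+v}+e_{u+v}\wedge e_u .
$$
Let $M(L)$ be the first term of the modular complex ([G2], s.~2.5),
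tensored with $\Q$. The differential of that complex is a Lie cobracket
$\delta$ on $M$, and iterating it we get a morphism $M\to Q$. The images of
the generators $\cor{x_0:\dots:x_m}$, where $x_0,\dots,x_m$ is an affine
basis, are denoted by the same symbols and called {\it correlators}.

\begin{theorem}\label{C} Let $m\leq 6$.

a) The correlators span $Q(L)$.

b) The cochain complex of $Q$ is a resolution of the Steinberg module:
$$
0\lra Q(L)\lra(\Lambda^2Q)(L)\lra\dots\lra(\Lambda^mQ)(L)\lra\St(L)\lra0 .
$$
\end{theorem}

{\bf Remark}. All three theorems use the classification of perfect Delaunay
polytopes in dimension $6$ [DD], which is computer assisted.
Theorem \ref{A} also uses Arthur's endoscopic classification [A], whose
last ingredients are supplied by the preprints [AGIKMS] and [H].

{\bf Remark}. We obtain no explicit bound for $p$ in Theorem \ref{A}, and we
do not claim that $6$ is the first depth where the conjecture fails. One
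would like to have Theorem \ref{B} for all $m$. Our proof does not give
this: Lemma \ref{tile} is false in rank $7$, for the lattice ${\sf E}_7$.

\vskip 2mm
{\bf 4. The structure of the paper}. Section 3 collects the facts we quote
about $C$ and $D$, and sets up the homological algebra. Sections 4 and 5
prove Theorem \ref{C}. Section 6 contains the estimates for the cohomology
of arithmetic groups, and section 7 the proofs of Theorems \ref{A}
and \ref{B}.

\section{The setup}

{\bf 1. The dihedral Lie algebra}. Set $\Gamma_m=GL(L)$ and
$$
W_{w,m}=\Q[{\rm Hom}(L,\mu_N)]\otimes S^{w-m}(L\otimes\Q).
$$
Let $D^+_{w,m}$ and $E_{w,m}$ be the duals of the $\Gamma_m$-coinvariants of
$M(L)\otimes W_{w,m}$ and $Q(L)\otimes W_{w,m}$. They form bigraded Lie
algebras, and there is a morphism $E\to D^+$. The generating series
$\{g_1,\dots,g_{m+1}|t_1:\dots:t_{m+1}\}$ of [G2] corresponds to
$$
\cor{v_1,\dots,v_{m+1}}\otimes[v_i\mapsto g_i]\otimes
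\exp\Bigl(\sum t_iv_i\Bigr).
$$
So, as in [G1], $D^+$ is defined by the double shuffle and inversion
equations. Its subalgebra $D$ is obtained by adding the distribution
equations and $I_1(e:e)=0$. In depth $1$ it has codimension $\leq1$ in each
weight, and codimension $0$ if $N=1$ and $w>1$. Moreover
\begin{equation}\label{diag}
D_{m,m}(\mu_p)=D^+_{m,m}(\mu_p)\qquad\mbox{for } m\geq2 .
\end{equation}
Indeed, here the distribution relation involves only $\{e:\dots:e\}$ and
the sum of all generators, and each of them is zero by the shuffle
relations.

Goncharov's comparison of the modular and Voronoi complexes ([G1],
Theorem 6.2, and [G3]; see [G2], s.~2.6) shows that $\delta$ is injective
on $M(L)$ for $m=2,3,4$. Thus, once Theorem \ref{C} is proved,
\begin{equation}\label{ED}
E_{w,m}\subset D^+_{w,m}\ \mbox{ for } m\leq6,\qquad
E_{w,m}=D^+_{w,m}\ \mbox{ for } m\leq4 .
\end{equation}

{\bf 2. The Galois Lie algebra}. We use three known facts.

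i) $C\subset D$. See [R], or Theorem 1.5 of [G3] together with s.~5.7
of [G2].

ii) $C_{w,1}=D_{w,1}$ ([G2], s.~7.2).

iii) Let ${\cal G}$ be the Galois Lie algebra graded by the weight only, so
that $C$ is its associated graded for the depth. Then $H_1({\cal G})$ maps
isomorphically onto $C_{\bullet,1}$ ([G2], s.~3.7 and 7.2--7.3).

For $N=p$ the group $\F_p^*$ acts on $\mu_p$, and hence on $W$, $E$ and $D$.
It preserves ${\cal G}$ and $C$, because in each weight it acts, up to
scalars, as conjugation by ${\rm Gal}(\overline\Q/\Q)$. By the inversion
relation $-1$ acts on $D_{w,m}$ by $(-1)^{w-m}$. We write $V^\circ$ for the
$\F_p^*$-invariants of $V$.

\vskip 2mm
{\bf 3. The algebra of a set of vectors}. Let $S\subset L$, and let $K$ be a
summand. Take the simplex whose vertices are the lines through the nonzero
vectors of $S\cap K$. Let $Z(S)(K)$ be its chain complex, modulo the faces
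which do not span $K\otimes\Q$. Its homology $A(S)(K)$ sits on the faces with
${\rm rk}\,K$ vertices. It is the top Orlik--Solomon group [OT], and a
subspace of $\St(K)=A(L)(K)$. Concatenation makes $Z(S)$ and $A(S)$ graded
commutative algebras. Set
$$
T_i(S)=\Tor_i^{A(S)}(\Q,\Q).
$$
A nonzero class in $T_i(S)(K)$ has {\it rank} $k={\rm rk}\,K$, {\it defect}
$d=k-i\geq0$ and {\it type} $(k,d)$. We say that $S$ has {\it no defect} if
all classes have $d=0$.

The indecomposables of $T(S)$ for the shuffle product are the generators of
the minimal model of $A(S)$. Those of defect $0$ form the subcoalgebra
$Q(S)\subset Q$ of elements which involve only lines through vectors of
$S$. So Theorem \ref{C}b) holds if $L$ has no defect.

In rank $\leq2$ Theorem \ref{C} expresses the contractibility of the modular
triangulation with its cusps. The triangles are linearly independent, and
every vertex of a finite chain of triangles occurs in its boundary. So the
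rank $2$ part of $Q(S)$ is spanned by the triangles which it contains. For
$m\geq3$ the component of ranks $(m-1,1)$ of $\delta\cor{x_0:\dots:x_m}$ is
\begin{equation}\label{cob}
\sum_{i \bmod (m+1)}\cor{x_0:\dots:\widehat x_i:\dots:x_m}\wedge
(e_{x_{i+1}-x_i}-e_{x_i-x_{i-1}}).
\end{equation}

{\bf 4. Deletion and contraction}. A {\it pattern} in a lattice $\Lambda$ is
a finite set $P$ of nonzero vectors, taken up to sign, such that $ks\in P$
with $k\in\Z$, $s\in\Lambda$ implies $s\in P$. Given a surjection
$\pi:L\to\Lambda$, the {\it cylinder} over $P$ is
$S=\pi^{-1}(\pm P\cup\{0\})$. We attribute the properties of $S$ to $P$.

Let $P'=P\sqcup\{s\}$ be another pattern, with cylinder $S'$. For a
primitive $v\in\pi^{-1}(s)$ let $S_v$ be the image of $S$ in $L/v$. A
{\it lift} of a summand of $L/v$ is a sublattice of $L$ projecting
isomorphically onto it. Summing over the lifts we get a map from the
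indecomposables of $T(S)$ to those of $T(S_v)$. Call the nonzero
homogeneous elements of its cokernel {\it obstructions}.

\begin{lemma}\label{block}
Every type occurring in $T(S')$ is the sum of a type occurring in $T(S)$,
possibly $(0,0)$, and of several blocks. A block is $(1,0)$ plus a possibly
empty sum of terms, each of which is either a type occurring in $T(S)$, or
$(k,d+1)$ where $(k,d)$ is the type of an obstruction.
\end{lemma}

{\bf Proof}. Put $A=A(S)$, $A'=A(S')$. The new lines are spanned by the
primitive $v\in\pi^{-1}(s)$. Two such vectors differ by an element of
${\rm Ker}\,\pi\subset S$. So if we add them one at a time, the contraction
at $v$ is always $S_v$. The deletion--contraction sequence [OT] shows that
the residues give an isomorphism of $A$-modules
$$
A'/A=\bigoplus_vR_v,\qquad R_v(K)=A(S_v)(K/v)\quad\mbox{for } K\ni v .
$$
The fiber of $\Q\otimes^{\mathbb L}_AA'\to\Q$ is a complex of $A'$-modules
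with homology $\Tor^A(\Q,A'/A)$. Tensoring with $\Q$ over $A'$, we see that
a type of $T(S')$ occurs either in $T(S)$ or in some
$\Tor^A(\Q,R_v)[1]\otimes T(S')$. By induction on the rank it remains to
show that the types of $\Tor^A(\Q,R_v)[1]$ are blocks.

Let $\widetilde A$ be the algebra on $L/v$ obtained by summing $A$ over the
lifts. Comparing the bar complexes, $\Tor^A(\Q,R_v)$ is
$\Tor^{\widetilde A}(\Q,A(S_v))$ with the rank raised by $1$. Take a
relative minimal model of $\widetilde A\to A(S_v)$. It presents this Tor as
the homology of a free graded commutative algebra on a space $U$, and gives
an exact sequence
$$
I_{i+1}(\widetilde A)\lra I_{i+1}(A(S_v))\lra U_i\lra I_i(\widetilde A),
$$
where $I_i$ denotes the indecomposables in $\Tor_i(\Q,\Q)$. So the types of
$U$ are of the two stated kinds. The lemma is proved.

\vskip 2mm
If $s$ is primitive then $S_v$ is the cylinder over the image $P/s$ of $P$
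in $\Lambda/s$, which we call the {\it contraction}. In all cases below it
is again a pattern. Since $L=(L/v)\times_{\Lambda/s}\Lambda$, we have:

a) a correlator in $Q(S_v)$ lifts if the images of its points in $\Lambda/s$
lift to points whose differences lie in $\pm P\cup\{0\}$. In particular
there are no obstructions of rank $1$;

b) there are no obstructions at all if a linear section of
$\Lambda\to\Lambda/s$ takes $P/s$ into $P$.

\section{Cylinders over small patterns}

In this section we assume that Theorem \ref{C} holds for the summands of
${\rm Ker}\,\pi$. This kernel does not change under contraction.

\vskip 2mm
{\bf 1. Graphs and slabs}. A graph gives a pattern in its root lattice,
with a vector $\epsilon_a-\epsilon_b$ for each edge $ab$. We allow this
lattice to be a summand of $\Lambda$. A {\it chordal} graph is one built by
successively attaching new vertices to cliques. A {\it slab} is a cylinder
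over $\{1\}\subset\Z$.

\begin{lemma}\label{slab}
a) The pattern of a chordal graph has no defect.

b) If $S$ is a slab then $Q(S)(L)$ is spanned by the correlators
$\cor{0:x_1:\dots:x_m}$ with $\pi(x_i)=1$.
\end{lemma}

{\bf Proof}. a) Add the edges $ab$ at a new vertex $a$ one at a time. The
contraction is the graph without $a$, and it lifts linearly. Apply
Lemma \ref{block}.

b) Let $t_v$ be dual to $e_v$. The Lie monomials in the $t_v$ separate the
elements of $Q(S)$. If $\pi(y)=0$ and $\pi(x)=1$ then
$[t_y+t_{x+y}+t_{x-y},\,t_x]$ vanishes on the triangles of $S$. So a
monomial of degree $L$ acts on $Q(S)$ as a combination of monomials in the
$t_x$ with $\pi(x)=1$. Hence $Q(S)(L)$ projects injectively to the cofree
Lie coalgebra on the corresponding letters. By (\ref{cob}) and induction,
$\cor{0:x_1:\dots:x_m}$ projects to the word $\pm[e_{x_1}|\dots|e_{x_m}]$.
These words span. The lemma is proved.

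\vskip 2mm
{\bf 2. Patterns of rank one and two}.

\begin{lemma}\label{int}
a) The pattern $\{1,\dots,a\}\subset\Z$ has no defect in ranks $\leq3$.

b) If $a\leq2$ then in ranks $\leq3$ the space $Q(S)$ is spanned by the
correlators with $|\pi(x_i-x_j)|\leq a$ for all $i,j$.
\end{lemma}

{\bf Proof}. a) When we add $s=a\geq2$ we have $S_v=L/v$. Its indecomposable
classes of rank $\leq2$ are spanned by correlators. They lift: choose the
points with $0\leq\pi(x_i)<a$. Apply Lemma \ref{block}.

b) Only $a=2$ and rank $3$ need a proof. The letters $v,v',v''$ will denote
primitive vectors with $\pi=2$, called {\it top}, and $x,y$ vectors with
$\pi=1$. Let $f\in Q(S)$. It is determined by
$\delta f=\sum_uf_u\wedge e_u$, where the $f_u$ are combinations of
triangles. We simplify $f$ by subtracting correlators, using (\ref{cob}).

For given $v,v',v''$, the coefficients in $\delta f$ of
$\cor{0:v:v'}\wedge e_{v''}$ and of its two cyclic shifts add up to zero,
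since $\delta^2f=0$. So the correlators $\cor{0:v:v':v''}$ remove these
terms. Next, $\cor{0:x:v:v'}$ removes the term $\cor{0:x:v}\wedge e_{v'}$
and creates no other term of these two kinds. Now no $f_v$ involves a top
letter.

Up to sign, the coefficient of $e_v$ in $\delta^2f=0$ is
\begin{equation}\label{res}
\delta f_v+\sum_ur_v(f_u)\wedge e_u=0 .
\end{equation}
Here $r_v$ sends the triangle with vertices $v,z,v-z$ to
$\pm(e_z-e_{v-z})$ and kills the triangles not containing $v$. Projecting
(\ref{res}) to $L/v$ we see that $f_v$ maps to zero there. A triangle of
$L/v$ has either one lift in $S$ without top vertices, or two such lifts
$\cor{0:x:y}$ and $\cor{v:x:y}$. So the correlators $\cor{0:x:y:v}$ make all
$f_v$ zero.

Now (\ref{res}) shows that no term $\cor{0:v:v'}\wedge e_u$ remains, and
that $\sum_ur_v(f_u)\otimes e_u$ is symmetric. It is therefore a symmetric
tensor in the elements $e_x-e_{v-x}$, and the correlators $\cor{0:x:v:y}$
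remove it. What is left has no top letters, so it lies in the slab. The
lemma is proved.

\vskip 2mm
Call a pattern in $\Z^2$ a {\it comb} if in some basis it consists of
$(0,1)$, possibly $(0,2)$, and at most four vectors $(1,j)$ with consecutive
$j$. The comb $\{(0,1),(1,0),(1,1),(1,2)\}$ is the root system ${\sf B}_2$.

\begin{lemma}\label{comb}
A comb has no defect in ranks $\leq3$, and ${\sf B}_2$ has none in ranks
$\leq4$.
\end{lemma}

{\bf Proof}. Start with the multiples of $(0,1)$ and add $(1,0),(1,1),\dots$
in turn. The contraction at $(1,i)$ is $\{1,\dots,a\}$ with $a\leq3$. We
check that its triangles lift. This is clear if two of the three points have
the same image in $\Z$. Otherwise the differences of the images are
$1,j,j+1$. If $j+1\leq i$ they lift, up to sign, to
$(0,1),(1,i-j),(1,i-j-1)$. If not, they lift to $(0,1),(0,1),(0,2)$. So
there are no obstructions of rank $\leq2$.

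For ${\sf B}_2$ we have $a\leq2$, and $a=2$ only at the last step. There
three consecutive integers lift to the points $(1,0),(1,1),(0,0)$. So by
Lemma \ref{int} there are no obstructions of rank $\leq3$. It remains to
apply Lemma \ref{block}.

\vskip 2mm
{\bf 3. Cubes}. For $I\subset\{1,\dots,r\}$ let $U^r_I$ be the set of
vectors in $\{0,1\}^r$ whose first nonzero coordinate has its index in $I$.
The {\it cube of rank $r$} is $U^r_{\{1\}}$. For $r=3$ we call it the
{\it square}. Add the vertices $(1,x)$ of the cube in lexicographic order.
After changing the signs of some coordinates, the contraction at $(1,x)$ is
$U^{r-1}_I$, where $I$ is the support of $x$.

The patterns $U^2_I$ are chordal. So is the square with one or both of $010$
and $001$ added: these are the graphs $K_4$ minus an edge and $K_4$.
Hence each $U^3_I$ is chordal, or the square, or one of
\begin{equation}\label{NF}
U^3_{\{1,2\}},\qquad U^3_{\{1,2,3\}} .
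\end{equation}
Each of these two is obtained from a chordal pattern by adding $011$. In the
coordinates $(x_1,x_2-x_3)$ the contraction is
$\{(0,1),(1,-1),(1,0),(1,1)\}={\sf B}_2$. Its two triples with zero sum (for
suitable signs) lift to $\{010,100,110\}$ and $\{010,101,111\}$. By Lemma
\ref{comb} the obstructions of rank $\leq4$ therefore have type $(3,0)$ or
$(4,0)$. So in ranks $\leq5$ a class of positive defect for (\ref{NF}) has
type $(4,1)$ or $(5,1)$.

\begin{proposition}\label{cube4}
An initial segment of the cube of rank $4$ has defect $\leq2$ in ranks
$\leq6$.
\end{proposition}

{\bf Proof}. The square occurs as a contraction only at $(1,1,0,0)$, and
there it lifts linearly. For the other contractions we have just seen that
an obstruction of type $(k,d)$ with $k\leq5$ has $k\geq2d+2$. Lemma
\ref{block} now gives, by induction, that all types with $1\leq k\leq6$
satisfy $k\geq2d+1$. The proposition is proved.

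\vskip 2mm
Call a pattern in a lattice of rank $r\geq2$ {\it tight} if, whenever
${\rm Ker}\,\pi$ has rank $\leq1$, the space $T_1(S)$ is concentrated in
rank $1$ and $T_2(S)$ in ranks $\leq r$. Chordal patterns and combs are
tight. If $P$ and $P/s$ are tight then so is $P\cup\{s\}$. Indeed, there are
no obstructions in $T_1$, so by Lemma \ref{block} a new class in $T_1$ has
rank $1$. A new class in $T_2$ has rank $2$, or rank $k+1$ where $k$ is the
rank of a class in $T_2(S_v)$.

\begin{proposition}\label{cube5}
The cube of rank $5$ is tight.
\end{proposition}

{\bf Proof}. By the above all $U^3_I$ are tight, and hence so is the cube of
rank $4$. We need all $U^4_I$ to be tight. If $1\notin I$ this is one of the
patterns $U^3_{I'}$, placed in a hyperplane. Otherwise start with the cube
of rank $4$ and add the remaining vectors $(0,y)$ in lexicographic order.
The contraction at $(0,y)$ is $(1,X)\cup(0,Y)$. Here $X\subset\Z^3/y$ is the
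image of $\{0,1\}^3$, and $Y$ is the image of the earlier vectors $y'$. We
show that it is tight.

i) {\it $y$ has one nonzero coordinate}. The contraction is one of the
$U^3_I$.

ii) {\it $y$ has two nonzero coordinates $a<b$}. Let $e$ be the third index,
and use the coordinates $(x_e,x_a-x_b)$. Then $X=\{0,1\}\times\{-1,0,1\}$.
The set $Y$ consists of some of the vectors $(1,j)$, $|j|\leq1$, and of
$(0,1)$, which is the image of the $a$-th unit vector. Start with
$(0,0,1)$, add $(1,X)$ in lexicographic order, and then the rest of $(0,Y)$.
The contraction at a point of $(1,X)$ consists of $(0,1)$, possibly $(0,2)$,
and zero or three consecutive vectors $(1,j)$. The contraction at $(0,1,j)$
is given by $(z,\alpha,\beta)\mapsto(z,\beta-j\alpha)$. It consists of
$(0,1)$, possibly $(0,2)$, and three or four consecutive vectors. All these
are combs.

iii) $y=111$. Then $Y$ is the root system ${\sf A}_2$, and $X$ consists of
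$0$ and the six roots. Start with $(0,Y)$ and $(1,0,0)$, which is chordal,
and add the vectors $(1,\rho)$, where $\rho$ is a root, in any order. Choose
a basis in which $\rho=(0,1)$ and the other roots are $\pm(1,0),\pm(1,1)$.
The contraction at $(1,\rho)$ consists of $(0,1),(1,0),(1,1)$ and some of
$(0,2),(1,-1),(1,2)$. It is a comb. The proposition is proved.

\section{Minimal vectors modulo $2$ and the modular complexes}

We prove Theorem \ref{C} by induction on $m={\rm rk}\,L\leq6$.

\vskip 2mm
{\bf 1. A covering by slabs}. Fix a coset $\Omega\neq2L^\vee$ of $2L^\vee$
in $L^\vee$. Call $u\in L$ {\it even} or {\it odd} according to the parity of
$h(u)$, $h\in\Omega$. Set $S_h=\{u: |h(u)|\leq1\}$. We view $u^2$ as a
quadratic form on $L^\vee$.

\begin{lemma}\label{tile}
Let $q\neq0$ be a positive semidefinite form with rational kernel. A vector
$h\in\Omega$ minimizes $q$ on $\Omega$ if and only if
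$q=\sum\lambda_iu_i^2$ with $\lambda_i>0$ and $u_i\in S_h$. In this case
$h'\in\Omega$ minimizes $q$ if and only if all $u_i$ lie in $S_{h'}$.
\end{lemma}

{\bf Proof}. If $u\in S_h$ then $h'(u)^2\geq h(u)^2$ by parity, with
equality exactly when $u\in S_{h'}$. So we only have to construct the
decomposition of $q$. If $q(h)=0$, any decomposition into squares of lattice
vectors will do. Otherwise divide by the kernel, so that $q$ is definite.
Then $0$ and $h$ are closest lattice points to $h/2$. So they are vertices
of a full dimensional Delaunay polytope, with some center $z$. The function
$f(x)=q(x-z)-q(z)$ is nonnegative on the lattice and vanishes at the
vertices.

Write $f$ as a sum of extreme elements of the cone of polynomials of degree
$\leq2$ which are nonnegative on the lattice. Each of them vanishes at the
same vertices. By Erdahl's theorem ([E], Theorem 2.1; see also [Du]) each is
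pulled back from a quotient lattice in which its zero set is a perfect
Delaunay polytope. The only such polytopes of dimension $\leq6$ are the
segment and the Schl\"afli polytope of ${\sf E}_6$ ([E], [DD]). It suffices
to decompose the quadratic parts of these summands.

For the segment the quadratic part is a multiple of $u^2$, and $u$ takes two
consecutive values on the zero set. So $u\in S_h$.

For the Schl\"afli polytope $L^\vee={\sf E}_6$, and $h$, being a difference
of two vertices, has norm $2$ or $4$. If $h$ is a root then all minimal
vectors of the dual lattice lie in $S_h$. The sum of their squares is
invariant under the Weyl group, and so is proportional to the form. If $h$
has norm $4$, choose orthonormal coordinates adapted to a sublattice
${\sf D}_5$, with $h=(2,0,0,0,0;0)$. The dual lattice contains the $16$
vectors $u_i=(\pm\frac12,\dots,\pm\frac12;\beta)$ with an even number of
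minus signs, and $u_0=(0,\dots,0;4\beta)$, where $\beta^2=1/12$. They lie in
$S_h$, and the form equals $\frac12u_0^2+\frac14\sum_{i=1}^{16}u_i^2$. The
lemma is proved.

\vskip 2mm
Let $Z_\Omega\subset Z(L)$ be the sum of the $Z(S_h)$, $h\in\Omega$. It is a
subalgebra, since the restrictions of $h\in\Omega$ to the two parts of a
summand $K_1\oplus K_2$ can be chosen independently.

\begin{lemma}\label{qis}
The inclusion $Z_\Omega\subset Z(L)$ is a quasiisomorphism.
\end{lemma}

{\bf Proof}. Let $X_K$ be the simplicial complex of finite sets of lines in
a summand $K\neq0$ whose generators lie in a common $S_h$. Filtering its
chains by their span and using induction on the rank, we see that it is
enough to prove that $X_K$ is acyclic. If all vectors of $K$ are even, it is
a simplex. Otherwise we may assume $K=L$.

The complex $X_L$ is covered by the simplices given by the $S_h$, and so is
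homotopy equivalent to the nerve of this covering. Take a finite subcomplex
of the nerve. For each of its faces choose a nonzero vector $u$ in the
corresponding intersection, and let $\Pi$ be the convex hull of these forms
$u^2$. For $h\in\Omega$ let $\Pi_h\subset\Pi$ be the closed convex set of
forms minimized by $h$. The tuples $(h(u)^2)_u$ of nonnegative integers have
finitely many minimal elements, so finitely many $\Pi_h$ cover $\Pi$.
Include among these $h$ the vertices of our subcomplex. The nerve of this
finite convex covering is contractible and contains our subcomplex. By Lemma
\ref{tile} it is contained in the first nerve. The lemma is proved.

\vskip 2mm
{\bf 2. The strata}. A {\it stratum} is the set $\Delta$ of minimal vectors
in $\Omega$ of a positive definite form. The convex hulls of the sets
$\{h\otimes h: h\in\Delta\}$ form a polytopal complex. Denote by
$c=c(\Delta)$ the dimension of such a polytope, and by $r$ the rank of
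$\Delta$. Put $S_\Delta=\bigcap_{h\in\Delta}S_h$.

Choose independent $h_1,\dots,h_r\in\Delta$. The tensors $h_i\otimes h_i$
are linearly independent, and no other $h\otimes h$ with $h\in\Delta$ lies
in their span. So $c\geq r-1$, with equality only if $\Delta=\{\pm h_i\}$.

The map $\pi=(h_1,\dots,h_r)$ takes $L$ onto a sublattice $\Lambda$ of the
lattice $\Lambda_r$ of integer vectors with coordinates of equal parity. The
set $\{\pm1\}^r/\pm$ in $\Lambda_r$ is the cube of rank $r$, and $S_\Delta$
is the cylinder over a subset $P$ of it. A small perturbation of the form
which remains constant on $\Delta$ has the same minimal vectors. So by Lemma
\ref{tile} the forms $u^2$, $u\in S_\Delta$, span the space of all forms
constant on $\Delta$. Hence $P$ has rank $r$, and
\begin{equation}\label{count}
\dim\,{\rm span}\{s^2: s\in P\}=r(r+1)/2-c .
\end{equation}

\begin{proposition}\label{strata}
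If $c\leq1$ then $S_\Delta$ has no defect. If $c=2$ then
$\Delta=\{\pm h_1,\pm h_2,\pm h_3\}$, $\Lambda=\Lambda_3$ and $P$ is the
square. If $c\geq3$ then all classes in $T(S_\Delta)(L)$ have defect $<c$.
\end{proposition}

{\bf Proof}. Since $m\leq6$, the defect is always $\leq5$. This settles
$c\geq6$.

Let $c\leq4$. If $r\leq2$ then $P$ is a basis and $c=r-1$. The four squares
of the vertices of the rank $3$ cube are independent. For the rank $4$ cube
there is one relation, and it involves all eight squares. So (\ref{count})
leaves the following further possibilities:
$$
\begin{array}{c|ccccc}
(r,c)&(3,2)&(3,3)&(4,3)&(4,4)&(5,4)\\ \hline
|P|&4&3&\geq7&6&\geq11
\end{array}
$$
In each case $P$ contains more than half of the cube, and hence an edge in
every direction. So $\Lambda=\Lambda_r$, and $P$ is the whole cube if
$c=r-1$.

In the case $(3,3)$ the pattern is a basis, and has no defect by Lemma
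\ref{slab}. The cases $(4,3)$ and $(5,4)$ follow from Propositions
\ref{cube4} and \ref{cube5}. In the case $(4,4)$ split the cube into two
classes by the product of the coordinates. Each vertex of one class is a
half sum, with signs, of the four vertices of the other. If one class were
contained in $P$, every $h\in\Delta$ would take odd values of size $\leq2$
on the other class, and $P$ would be the whole cube. So the two missing
vertices lie in different classes. Up to sign they differ in one coordinate.
Thus a symmetry of the cube takes $P$ to an initial segment, and Proposition
\ref{cube4} applies.

Let $c=5$. It suffices to show that $A(S_\Delta)$ is generated in rank $1$.
We follow the method of Ash and Rudolph [AR]. Let
$u_1,\dots,u_k\in S_\Delta$ be independent vectors which are not a basis of
a summand. We need a nonzero $u=\sum\lambda_iu_i\in S_\Delta$ with all
$|\lambda_i|<1$. Then the symbol of the $u_i$ is the sum of the symbols
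obtained by replacing one $u_i$ by $u$, and the nonzero ones among these
have smaller index.

Start with a nonzero $u\in L$ with all $|\lambda_i|\leq1/2$. Let $\nu$ be the
sum of the $|\lambda_i|$ over the odd $u_i$, so that $|h(u)|\leq\nu\leq3$ for
$h\in\Delta$. If $u$ is even and $\nu<2$, we are done. If $u$ is even and
$\nu\geq2$, take the odd $u_i$ with the largest $|\lambda_i|=\mu$ and
subtract ${\rm sgn}(\lambda_i)u_i$ from $u$. Then $u$ becomes odd and
$\nu\leq5\mu+1-\mu\leq3$. So we may assume that $u$ is odd, and we are done
unless $\nu=3$. In that case there are six odd $u_i$ and all
$\lambda_i=\pm1/2$. Changing an even number of signs gives $16$ pairs $\pm u$
of odd vectors. Such a $u$ fails only if $\Delta$ contains the $h$ with
$h(u_i)=2\lambda_i$. The $16$ corresponding tensors $h\otimes h$ are
linearly independent, because $1$ and the $x_ix_j$ are all the characters of
the group of even sign changes modulo $\pm1$. Since $c<15$, some $u$ works.
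The proposition is proved.

\vskip 2mm
{\bf 3. Proof of Theorem \ref{C}}. Denote by $B(Z)$ the degree $L$ part of
the bar complex of an algebra $Z$. By Lemma \ref{qis}, $B(Z_\Omega)$
computes $T(L)(L)$. A basis element $[\sigma_1|\dots|\sigma_i]$ of it lies
in $B(Z(S_\Delta))$ if and only if all its vertices $u$ lie in $S_\Delta$.
By Lemma \ref{tile} these $\Delta$ are exactly the faces of one polytope,
the one attached to the definite form $\sum u^2$. So the double complex
\begin{equation}\label{MV}
\dots\lra\bigoplus_{c(\Delta)=1}B(Z(S_\Delta))\lra
\bigoplus_{c(\Delta)=0}B(Z(S_\Delta))
\end{equation}
is a resolution of $B(Z_\Omega)$. In its spectral sequence a class of defect
$d$ in $T(S_\Delta)(L)$ contributes to the defect $d-c$ of the limit, and
the limit has only defects $\geq0$. By Proposition \ref{strata} only the
columns $c=0$ and $c=2$ can contribute. The column $c=0$ consists of slabs.

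Let $c(\Delta)=2$, and take a class of defect $d\geq2$. Let $S^*$ be the
cylinder over the square together with the three vectors
$2\epsilon_i\in\Lambda_3$. Consider the subcomplex of (\ref{MV}) formed by
the $B(Z(S_{\Delta'}\cap S^*))$ with $\Delta'\subset\Delta$. For
$\Delta'\neq\Delta$ the pattern is the square with one or two of the
$2\epsilon_i$ added. It is $K_4$ minus an edge or $K_4$, and has no defect.
The two possible differentials of our class land in defects $d$ and $d-1$,
so they vanish. Hence the class extends to a cycle of this subcomplex. The
image of this cycle in $B(Z(L))$ is supported on $S^*$, and $S^*$ lies in
the slab of the covector $(h_1+h_2)/2$.

We conclude that $T(L)(L)$ is spanned by the images of the spaces $T(S)(L)$,
where $S$ runs through all slabs. By Lemma \ref{slab} it has no defect, and
its indecomposables are spanned by correlators. Theorem \ref{C} is proved.

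\section{Cohomology of some congruence subgroups of $GL_m(\Z)$}

Set ${\cal S}_j(w,m)=H_j(\Gamma_m,\St(L)\otimes W_{w,m})$. By the
Borel--Serre duality [BS]
$$
{\cal S}_j(w,m)=H^{\binom m2-j}(\Gamma_m,W_{w,m}\otimes{\det}^{m-1}).
$$

{\bf 1. Upper bounds}.

\begin{proposition}\label{up}
a) Let $N=p\to\infty$, with $w\geq m\geq3$ fixed. Then
$\dim{\cal S}_j(w,m)=o(p^m)$ and $\dim{\cal S}_j(w,m)^\circ=o(p^{m-1})$.

b) Let $N=1$ and let $m$ be fixed. Then $\dim{\cal S}_j(w,m)=O(w)$.

c) Let $N=p$, $m\in\{3,4,5\}$ and $j\geq m$. Then
$\dim{\cal S}_j(m,m)=o(p^{m-2})$.
\end{proposition}

{\bf Proof}. a) Pass to the principal congruence subgroup $\Gamma$ of level
$3$. For $m\geq3$ its $L^2$-Betti numbers vanish [B]. By [BJ], Theorem 1.1,
they still vanish after twisting by a finite dimensional representation $V$.
Let $X_p$ be $\F_p^m$ or $\F_p^m/\F_p^*$. For each $\gamma\neq1$ in $\Gamma$
the proportion of its fixed points in $X_p$ tends to $0$. The sofic
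approximation theorem ([J], Theorem 1.3) therefore gives
$\dim H^*(\Gamma,V\otimes\Q[X_p])=o(|X_p|)$.

We note a consequence. Consider the cuspidal representations of $GL_k$ over
$\Q$ with conductor dividing $p$ and a fixed cohomological infinitesimal
character. They contribute independent classes to such cohomology groups
[Cl]. So
\begin{equation}\label{cusp}
\begin{array}{l}
\mbox{their number is $O(p^k)$, and $o(p^k)$ if $k\geq3$;}\\
\mbox{for trivial central character it is $O(p^{k-1})$, and $o(p^{k-1})$ if
$k\geq3$.}
\end{array}
\end{equation}

b) Let $V$ have highest weight $(k,\lambda_2,\dots,\lambda_m)$ with bounded
$\lambda_i$. We show by induction on $m$ that $\dim H^*(\Gamma,V)=O(k)$ for
any fixed subgroup $\Gamma$ of finite index. For $m\leq2$ we have
$\dim V=O(k)$. For $m\geq3$ and large $k$ the $SL_m$-module $V$ is not self
dual. So the interior cohomology vanishes ([BW], II.6.12), and
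$H^*(\Gamma,V)$ injects into the cohomology of the Borel--Serre boundary. By
Kostant's theorem the latter is built from the cohomology of proper Levi
subgroups. There one block has a weight of the same form, and the others
have bounded weights.

c) We have to bound $H^k(\Gamma_1(m;p)\cap SL_m(\Z),{\mathbb C})$ for
$k\leq0,2,5$ respectively. Here $\Gamma_1(m;p)$ is the stabilizer of a
nonzero vector modulo $p$. The case $m=3$ is clear. By Franke's theorems
([F], Theorems 14, 18, 19) the dimension is at most the sum of the
dimensions of the spaces
\begin{equation}\label{Fr}
({\rm Ind}\,\tau_f)^{K_1(p)}\otimes
H^{k-\ell}({\mathfrak l},{\mathfrak k};\tau_\infty\otimes F).
\end{equation}
Here $\tau=\otimes_i\tau_i|\det|^{\lambda_i}$ is a representation of a
standard Levi subgroup $\prod GL_{m_i}$, with $\tau_i$ unitary and in the
discrete spectrum, and $\lambda_1\geq\lambda_2\geq\dots$. The induced
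representation has the infinitesimal character $\rho$ of the trivial one.
Further, ${\mathfrak l}=\oplus\,{\mathfrak{sl}}_{m_i}$,
${\mathfrak k}=\oplus\,{\mathfrak{so}}_{m_i}$, and $F$ is the matching
Kostant module, of length $\ell$.

The entries of $\rho$ are divided into sets $\Sigma_i$, and in a nonzero
term $\Sigma_i$ is symmetric about $\lambda_i$ ([BW], II.6.12). The length
$\ell$ counts the pairs $a\in\Sigma_i$, $b\in\Sigma_{i'}$ with $i<i'$ and
$a>b$. The reflection $(a,b)\mapsto(2\lambda_i-a,2\lambda_{i'}-b)$ turns a
pair with $a<b$ into a pair with $a>b$. Hence
$\ell\geq\frac12\sum_{i<i'}m_im_{i'}$.

Each space (\ref{Fr}) has dimension bounded independently of $p$. If it is
nonzero, at most one member of the cuspidal support of $\tau$ is ramified,
and that member has conductor $p$. Indeed, the stabilizer of a nonzero
vector modulo $p$ in a parabolic subgroup imposes a condition on only one
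block of the Levi quotient. There are $O(1)$ choices for the unramified
members.

Let $m=4$ and $k\leq2$. A nontrivial irreducible unitary representation of
$SL_4(\R)$ has no cohomology below degree $3$ [BW]. For a proper Levi
subgroup $\ell\geq2$, so $k-\ell=0$. In both cases $\tau$ is a character,
and we get $O(p)$.

Let $m=5$ and $k\leq5$. A cuspidal representation of $GL_a$ has cohomology
only in degrees $\geq[a^2/4]$ ([Cl], Lemme 3.14). So a cuspidal factor $GL_5$
requires $k\geq6$, and a cuspidal factor $GL_4$ requires $k\geq4+2$. Thus all
members of the cuspidal support have rank $\leq3$, and (\ref{cusp}) gives
$o(p^3)$. The proposition is proved.

\vskip 2mm
{\bf 2. Cusp forms on $GL_6$ of prime conductor}.

\begin{proposition}\label{low}
There is $\kappa_0>0$ such that $\dim{\cal S}_5(6,6)^\circ\geq\kappa_0p^3$
for all large $p$.
\end{proposition}

{\bf Proof}. Consider the cuspidal representations of $GL_6$ with conductor
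$p$, trivial central character and infinitesimal character
$(\pm\frac52,\pm\frac32,\pm\frac12)$. Each has a new vector, and contributes
to the cohomology of the stabilizer of a line modulo $p$ in degrees
$9,10,11$. It does so both with trivial coefficients and with coefficients
$\det$ ([Cl], Lemme 3.14). So it contributes to ${\cal S}_5(6,6)^\circ$, and
it suffices to find $\kappa_0p^3$ such representations.

Let $G$ be the special orthogonal group of the lattice ${\sf E}_7$. It is
compact at infinity and split at all primes. Take a hyperspecial subgroup at
each prime other than $p$. At $p$ take the paramodular subgroup $K_p$, that
is, the parahoric subgroup whose reductive quotient is the split $SO_6$. The
Siegel parahoric subgroup has index $(1+p)(1+p^2)$ in $K_p$, and index
$(1+p)(1+p^2)(1+p^3)$ in a hyperspecial subgroup. So the mass at this level
is a fixed multiple of $p^3+1$. The dimension of the space of automorphic
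forms of this level which are trivial at infinity is at least the mass.

By the multiplicity formula of Arthur and Ta\"\i bi [A], [T], each
constituent $\tau$ of this space has a parameter $\psi=\boxplus_i\Pi_i[d_i]$
with the infinitesimal character above. Here $\Pi_i$ is a self dual cuspidal
representation of $GL_{n_i}$, $\sum n_id_i=6$, and $\Pi_i$ is symplectic if
$d_i$ is odd. Each $\psi$ accounts for a subspace of bounded dimension.
Indeed, the local packets are multiplicity free [M] and of bounded size,
they have at most one unramified member, and the space of Iwahori fixed
vectors has dimension $\leq48$.

The Langlands parameter of $\tau_p$ is read off from an induced
representation $\delta_1\times\dots\times\delta_s\rtimes\sigma$ having
$\tau_p$ as a subquotient. The $\delta_i$ are essentially square integrable,
and $\sigma$ is a square integrable representation of $SO_{2a+1}(\Q_p)$. The
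normalizer of $K_p$ is a special maximal compact subgroup. By the Iwasawa
decomposition the $\delta_i$ are therefore spherical, hence unramified
characters, and $\sigma$ has a paramodular vector of level $p$. Lachauss\'ee
[L] proved that no square integrable representation with $a\geq2$ has such a
vector. So either $a=0$, or $\sigma$ is an unramified twist of the Steinberg
representation of $PGL_2$. Thus the parameter of $\tau_p$ is trivial on the
inertia and has monodromy of rank $\leq1$.

By the closure ordering theorem [HLLZ], the Langlands parameter attached to
$\psi_p$ has the same semisimplification as that of $\tau_p$, and its
monodromy lies in the closure of the orbit of the monodromy of $\tau_p$.
Hence $\prod_i{\rm cond}(\Pi_i)^{d_i}$ divides $p$. So at most one $\Pi_i$ is
ramified. It has conductor $p$ and $d_i=1$, so it is symplectic and has
trivial central character. There are $O(1)$ choices for the unramified
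$\Pi_i$. By (\ref{cusp}) the parameters with a ramified constituent on $GL_2$
or $GL_4$ number $o(p^3)$. So, up to $o(p^3)$, our space is accounted for by
cuspidal representations of $GL_6$ of the required kind. The proposition is
proved.

\section{Proofs of Theorems \ref{A} and \ref{B}}

{\bf 1. The homology of the Lie algebra $E$}. All depths are now $\leq6$.
Call a family of spaces of bidegree $(w,m)$ {\it small} if its dimension is
$o(p^m)$ in the case $N=p\to\infty$, and $O(w^{m-2})$ in the case $N=1$.
Since $Q(L)$ is a cyclic module, $E_{w,m}$ embeds into the dual of $W_{w,m}$.
So for $N=1$ it has dimension $O(w^{m-1})$, and for $N=p$ each character of
$\F_p^*$ occurs in it $O(p^{m-1})$ times. The same holds for $D^+$, and so
for $C$. The tensor product of a small family with such a family, or with
another small one, is small. For $N=p$ we also use the inequality
\begin{equation}\label{char}
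\dim(V\otimes V')^\circ\ \leq\ \dim V\cdot
(\mbox{the largest multiplicity of a character in }V').
\end{equation}

Set ${\cal E}_q(w,m)=H_q(\Gamma_m,Q(L)\otimes W_{w,m})$. Thus ${\cal E}_0$ is
dual to $E$. For $m\leq2$ the module $Q(L)$ is induced from a finite
subgroup, so ${\cal E}_q=0$ for $q\geq1$.

The resolution of Theorem \ref{C}b) gives a spectral sequence. By Shapiro's
lemma and the K\"unneth formula its first term is the graded exterior
algebra on ${\cal E}_*$. The part with $i$ factors and total degree $q$
contributes to ${\cal S}_{q+m-i}$, and the $r$-th differential takes $(i,q)$
to $(i+r,q+r-1)$. The row $q=0$ is the cochain complex of $E$. Let
${\cal P}$ be the sum of all terms with $i\geq2$ and $q\geq1$. Then in each
bidegree $(w,m)$, and for each character of $\F_p^*$ separately,
\begin{eqnarray}
\dim{\cal E}_q&\leq&\dim{\cal S}_{q+m-1}+\dim{\cal P}\qquad(q\geq1),
\label{i1}\\
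\dim H_i(E)&\leq&\dim{\cal S}_{m-i}+\dim{\cal P},\label{i2}\\
\dim H_1(E)&\geq&\dim{\cal S}_{m-1}-\dim{\cal P}.\label{i3}
\end{eqnarray}
Each character occurs $O(p^{m-1})$ times in ${\cal S}_j$. By (\ref{i1}) and
induction on $m$ the same is true for every term of the spectral sequence.

Every term of ${\cal P}$ has a factor ${\cal E}_q$ with $q\geq1$ and of
smaller depth. So (\ref{i1}), Proposition \ref{up}a), b) and induction show
that ${\cal P}$ and the ${\cal E}_q$ with $q\geq1$ are small. Now (\ref{i2})
and (\ref{char}) give
\begin{equation}\label{HE}
H_i(E)_{w,m}\mbox{ is small, and }\ \dim H_i(E)^\circ_{w,m}=o(p^{m-1}),
\qquad 3\leq m\leq6 .
\end{equation}
The space $H_1(E)_{w,2}$ is dual to $H^0(\Gamma_2,W_{w,2}\otimes\det)$. It
has bounded dimension, so it is small too.

\vskip 2mm
{\bf 2. Proof of Theorem \ref{B}}. We first prove the two formulas with $E$
in place of $C$. For $m=1,2$ they hold because $Q(L)$ is induced from a
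character, trivial on $-1$, of a group of order $2$ or $12$. For $m\geq3$ the
Euler characteristic of $(\Lambda^*E)_{w,m}$ is of small size by (\ref{HE}).
Up to a small error $\dim\Lambda^iE=\frac1{i!}\dim E^{\otimes i}$. So by
induction the formulas hold with the constants $a_m$ determined by
$$
\exp\Bigl(-\sum a_mx^m\Bigr)\equiv1-\frac x2+
\Bigl(\frac18-\frac1{12}\Bigr)x^2\pmod{x^7}.
$$
These are the constants of s.~2.2.

Let $C'$ be the subalgebra generated by $C_{\bullet,1}$. By (\ref{ED}) it
lies in $E$. The quotient $E/C'$ is small in depth $1$ by s.~3.1--3.2, and
$H_1(E)$ is small in depths $\geq2$. So $E/C'$ is small, by induction on the
depth.

The depth filtration gives a spectral sequence from $H_*(C)$ to
$H_*({\cal G})$. By iii) of s.~3.2 no part of $H_1(C)$ of depth $\geq2$
survives in it. Hence, for each character separately,
\begin{equation}\label{depth}
\dim H_1(C)_{w,m}\ \leq\ \sum_{2\leq m'<m}\dim H_2(C)_{w,m'},\qquad m\geq2 .
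\end{equation}
The right hand side is $O(p^{m-1})$, respectively $O(w^{m-2})$. So $H_1(C)$ is
small in depths $\geq2$, and $C/C'$ is small. Theorem \ref{B} is proved.

\vskip 2mm
{\bf 3. Proof of Theorem \ref{A}}. Let $N=p$. We write $E_m$, $C_m$, $D_m$
for the diagonal components.

{\it The generators of $E$}. By (\ref{i1}), Proposition \ref{up}c) and
induction,
$$
\dim{\cal E}_q(a,a)=o(p^{a-2})\qquad\mbox{for } q\geq1,\quad 3\leq a\leq5 .
$$
Each term of ${\cal P}(6,6)$ has such a factor. In the product of the other
factors each character occurs $O(p^{5-a})$ times. So
$\dim{\cal P}(6,6)^\circ=o(p^3)$ by (\ref{char}). Now (\ref{i3}) and
Proposition \ref{low} give
\begin{equation}\label{many}
\dim E_6^\circ-\dim[E,E]_6^\circ\ \geq\ \kappa_0p^3-o(p^3).
\end{equation}

{\it The generators of $C$}. In depths $\leq4$ we have $C'\subset C\subset E$
by (\ref{ED}), and $E/C$ is small. Comparing the chain complexes of $C$ and
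$E$ we get, in these depths,
$$
\dim H_2(C)\leq\dim H_2(E)+\dim\bigl((E/C)\otimes\Lambda^2E\bigr),
$$
and the same for the invariants. By (\ref{HE}) and (\ref{char}),
$$
\dim H_2(C)_{5,3}=o(p^3),\qquad\dim H_2(C)^\circ_{6,4}=o(p^3).
$$
Also $\dim H_2(C)_{6,2}=O(p^2)$. The action of $-1\in\F_p^*$ shows that only
the terms with $m'\equiv m\pmod2$ are needed in (\ref{depth}). Therefore
\begin{equation}\label{few}
\dim H_1(C)_{5,5}=o(p^3),\qquad\dim H_1(C)^\circ_{6,6}=o(p^3).
\end{equation}

{\it The comparison}. Choose an $\F_p^*$-stable complement $V$ to $[C,C]_5$
in $C_5$. Since $C_m\subset E_m$ for $m\leq4$, we have
$$
[C,C]_6\subset[E,E]_6+[C_1,V].
$$
The characters occur in $C_1$ with bounded multiplicity. So (\ref{char}) and
(\ref{few}) give
$$
\dim C_6^\circ\leq\dim[E,E]_6^\circ+o(p^3).
$$
On the other hand $E_6\subset D_6$ by (\ref{diag}) and (\ref{ED}). Since
$C_6\subset D_6$, we conclude from (\ref{many}) that
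$$
\dim D_6-\dim C_6\ \geq\ \dim D_6^\circ-\dim C_6^\circ\ \geq\
\kappa_0p^3-o(p^3).
$$
None of the estimates depends on $l$. Theorem \ref{A} is proved.

\vskip 5mm\noindent
{\bf REFERENCES}
\begin{itemize}
\item[{[A]}] Arthur J.: {\it The endoscopic classification of
representations}. AMS Colloquium Publ. 61, 2013.
\item[{[AR]}] Ash A., Rudolph L.: {\it The modular symbol and continued
fractions in higher dimensions}. Invent. Math. 55 (1979).
\item[{[AGIKMS]}] Atobe H., Gan W.T., Ichino A., Kaletha T., M\'\i nguez A.,
Shin S.W.: {\it Local intertwining relations and co-tempered $A$-packets of
classical groups}. arXiv:2410.13504.
\item[{[B]}] Borel A.: {\it The $L^2$-cohomology of negatively curved
Riemannian symmetric spaces}. Ann. Acad. Sci. Fenn. 10 (1985).
\item[{[BS]}] Borel A., Serre J.-P.: {\it Corners and arithmetic groups}.
Comment. Math. Helv. 48 (1973).
\item[{[BW]}] Borel A., Wallach N.: {\it Continuous cohomology, discrete
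subgroups, and representations of reductive groups}. Second edition, AMS,
2000.
\item[{[BJ]}] Boschheidgen J., Jaikin-Zapirain A.: {\it Twisted $L^2$-Betti
numbers for sofic groups}. arXiv:2201.03268.
\item[{[Br]}] Brown F.: {\it Depth-graded motivic multiple zeta values}.
Compos. Math. 157 (2021).
\item[{[CRR]}] Charlton S., Radchenko D., Rudenko D.: {\it Multiple
polylogarithms and the Steinberg module}. arXiv:2505.02202.
\item[{[Cl]}] Clozel L.: {\it Motifs et formes automorphes: applications du
principe de fonctorialit\'e}. In: Automorphic forms, Shimura varieties, and
$L$-functions I, Academic Press, 1990.
\item[{[DD]}] Deza M., Dutour M.: {\it The hypermetric cone on seven
vertices}. Experiment. Math. 12 (2003).
\item[{[Du]}] Dutour Sikiri\'c M.: {\it The seven dimensional perfect
Delaunay polytopes and Delaunay simplices}. arXiv:1505.03687.
\item[{[E]}] Erdahl R.: {\it A cone of inhomogeneous second-order
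polynomials}. Discrete Comput. Geom. 8 (1992).
\item[{[F]}] Franke J.: {\it Harmonic analysis in weighted $L_2$-spaces}.
Ann. Sci. \'Ecole Norm. Sup. 31 (1998).
\item[{[G1]}] Goncharov A.B.: {\it Multiple polylogarithms, cyclotomy and
modular complexes}. Math. Res. Letters 5 (1998).
\item[{[G2]}] Goncharov A.B.: {\it The dihedral Lie algebras and Galois
symmetries of $\pi_1^{(l)}({\mathbb P}^1-(\{0,\infty\}\cup\mu_N))$}.
arXiv:math/0009121.
\item[{[G3]}] Goncharov A.B.: {\it Motivic fundamental group of
${\mathbb G}_m-\mu_N$ and modular manifolds}. arXiv:1910.10321.
\item[{[H]}] Halleck-Dub\'e C.: {\it The weighted fundamental lemma for
non-split groups}. arXiv:2611.26750.
\item[{[HLLZ]}] Hazeltine A., Liu B., Lo C.-H., Zhang Q.: {\it The closure
ordering conjecture on local Arthur packets of classical groups}.
arXiv:2209.03816.
\item[{[J]}] Jaikin-Zapirain A.: {\it The base change in the Atiyah and the
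L\"uck approximation conjectures}. Geom. Funct. Anal. 29 (2019).
\item[{[L]}] Lachauss\'ee G.: {\it Autour de l'\'enum\'eration des
repr\'esentations automorphes cuspidales alg\'ebriques de $GL_n$ sur $\Q$ de
conducteur $>1$}. arXiv:2011.08237.
\item[{[MNP]}] Miller J., Nagpal R., Patzt P.: {\it Stability in the
high-dimensional cohomology of congruence subgroups}. Compos. Math. 156
(2020).
\item[{[MPW]}] Miller J., Patzt P., Wilson J.: {\it On rank filtrations of
algebraic $K$-theory and Steinberg modules}. J. Eur. Math. Soc. (2025).
\item[{[M]}] M\oe glin C.: {\it Multiplicit\'e 1 dans les paquets d'Arthur
aux places $p$-adiques}. Clay Math. Proc. 13, 2011.
\item[{[OT]}] Orlik P., Terao H.: {\it Arrangements of hyperplanes}.
Springer, 1992.
\item[{[R]}] Racinet G.: {\it Doubles m\'elanges des polylogarithmes
multiples aux racines de l'unit\'e}. Publ. Math. IHES 95 (2002).
\item[{[RB]}] Ryshkov S.S., Baranovskii E.P.: {\it $C$-types of
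$n$-dimensional lattices and $5$-dimensional primitive parallelohedra}.
Trudy Mat. Inst. Steklov. 137 (1976).
\item[{[T]}] Ta\"\i bi O.: {\it Arthur's multiplicity formula for certain
inner forms of special orthogonal and symplectic groups}. J. Eur. Math. Soc.
21 (2019).
\end{itemize}

\end{document}
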